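\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amscd}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\id}{\operatorname{id}}

\title[H\"older stability of generic maps]{H\"older stability of generic maps of manifolds with boundary and of their singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We first prove that, in all dimensions, a generic smooth map of a compact manifold, possibly with boundary, is stable under a bi-Lipschitz homeomorphism of the target and a bi-H\"older homeomorphism of the source. The latter is uniformly bi-Lipschitz on the level sets, singular ones included, and its exponent depends only on the dimensions. This strengthens the topological stability theorem of Thom and Mather. We then show that the exponent has to tend to zero as the dimensions grow.
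\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact smooth manifold of dimension $n\geq1$, whose boundary is allowed to be non-empty, and let $N$ be a smooth manifold of dimension $p\geq1$ with empty boundary. We embed both in Euclidean spaces and measure distances there. Given $0<\alpha\leq1$, each smooth map $f\colon M\to N$ defines a metric on $M$:
\[
d_f(x,x')=|x-x'|+|f(x)-f(x')|^\alpha .
\]
We call two maps $f,g\colon M\to N$ \emph{$\alpha$-equivalent} if there is a commutative diagram
\[
\begin{CD}
(M,d_f) @>\varphi>> (M,d_g)\\
@VfVV @VVgV\\
N @>\psi>> N
\end{CD}
\]
in which $\varphi$ is a bi-Lipschitz homeomorphism for the indicated metrics and $\psi$ is a locally bi-Lipschitz homeomorphism. This is an equivalence relation, and it does not depend on the embeddings. It applies in the same way to map germs.

For the ordinary metric, $\varphi$ and $\varphi^{-1}$ are H\"older of exponent $\alpha$. Moreover, $\varphi$ maps each level set $f^{-1}(y)$ onto $g^{-1}(\psi(y))$ by a bi-Lipschitz homeomorphism whose constant is independent of $y$. Thus the \emph{fibers} of the two maps, that is, their germs along the level sets \cite{Saeki}, are identified in a sense which lies between $C^\infty$ equivalence and $C^0$ equivalence.

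We give $C^\infty(M,N)$ the $C^\infty$ topology, and call $f$ \emph{$\alpha$-stable} if all maps in some neighborhood of $f$ are $\alpha$-equivalent to it. Such maps form an open set. Replacing $\varphi$ and $\psi$ by $C^r$ diffeomorphisms, or by arbitrary homeomorphisms, we get the usual $C^r$ stability and $C^0$ stability.

For closed $M$, Mather \cite{MatherVI} proved that $C^\infty$ stable maps are dense exactly in the nice dimensions, and the same restriction applies to $C^1$ stable maps \cite{dPW}. In contrast, $C^0$ stable maps are always dense, by the theorem of Thom and Mather \cite{Thom,Mather76,GWDL}. Its proof integrates controlled vector fields, which need not be continuous, and it gives no modulus of continuity for $\varphi$ or $\psi$. The theory of singular fibers rests on this theorem. Saeki \cite{Saeki} built his universal complex on $C^0$ equivalence. Saeki and Yamamoto \cite{SY} extended it to manifolds with boundary, and found that the $C^0$ and $C^\infty$ classifications of fibers agree for $(n,p)=(3,2)$.

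How much regularity survives outside the nice dimensions has been asked mainly for Lipschitz homeomorphisms; see \cite{CNR,RT} and \cite[\S9]{Ruas}. Families of analytic sets are generically bi-Lipschitz trivial, by Mostowski \cite{Mostowski} and Parusi\'nski \cite{Parusinski}, but the bi-Lipschitz classification of maps has moduli \cite{HP,Fernandes}. Shiota's semialgebraic isotopy lemmas \cite{Shiota} yield H\"older trivializations of finite-dimensional semialgebraic families of Thom maps. They do not cover a full neighborhood in $C^\infty(M,N)$. We know of no earlier H\"older form of the Thom--Mather theorem, even for closed manifolds.

Our main result (Theorem~\ref{thm:main}) is that \emph{for every $(n,p)$ there is $\alpha>0$ such that the $\alpha$-stable maps form an open dense subset of $C^\infty(M,N)$, for all $M$ and $N$ as above}. Thus the homeomorphism of the target, and the homeomorphisms between the level sets, can be taken bi-Lipschitz in all dimensions. A loss occurs only in the source, between different level sets. This loss cannot be avoided: for $n=p+1$, the exponent is at most of order $p^{-1/2}$ (Theorem~\ref{thm:decay}).

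The proof needs neither Whitney stratifications nor control data. We obtain the vector fields from the finiteness principle of Fefferman and Shvartsman \cite{FS}, which reduces their existence to a problem on boundedly many points. That problem is solved by resolution of singularities. Conditions on finite chains of points go back to \cite{Mostowski}, and bounds on logarithmic derivatives obtained by blowing up go back to \cite{Hironaka,Parusinski}. The passage from an analytic unfolding to all nearby smooth maps follows Mather's idea \cite{Mather76}.

The sections are arranged as follows. In \S2, we state the finiteness principle and prove a lemma on logarithmic derivatives. In \S3, we construct compatible vector fields on the source and target of an analytic map. In \S4, we deduce the density theorem. In \S5, we bound the exponent from above.

We use the following conventions. Analytic means real analytic. We write $\Sigma(f)$ for the set of points of $M$ where $df$ is not surjective, together with the points of $\partial M$ where $d(f|_{\partial M})$ is not surjective. Near the boundary, coordinates are chosen so that $M=\{x_1\geq0\}$. The notation $A\lesssim B$ means that $A\leq CB$ for a constant $C$ independent of the points considered.

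\section{Finite configurations}

This section provides the two tools used in \S3. The first is a special case of \cite[Theorem~1.1]{FS}.

\begin{thm}[Fefferman and Shvartsman]\label{thm:FS}
Let $(Z,\rho)$ be a metric space, let $\lambda>0$, and let $K_z\subset\R^q$, $z\in Z$, be non-empty compact convex sets. Suppose that for any $2^q$ points $z_i\in Z$ there are $v_i\in K_{z_i}$ with $|v_i-v_j|\leq\lambda\rho(z_i,z_j)$. Then there is a Lipschitz map $v\colon Z\to\R^q$ with $v(z)\in K_z$ for all $z$.
\end{thm}

\begin{lem}\label{lem:log}
Let $Z\subset\R^q$ and $T\subset\R^r$ be compact, and let $h_j$ be finitely many analytic functions on a neighborhood of $Z\times T$. Then, for almost every $t\in T$, there is a constant $C$ with the following property. For each $z\in Z$ and each unit vector $e\in\R^r$, there is $w\in\R^q$ such that
\[
|w|\leq C,\qquad |(dh_j)_{(z,t)}(w,e)|\leq C|h_j(z,t)|\quad\text{for all }j.
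\]
\end{lem}

\begin{proof}
On each component of the neighborhood, apply Hironaka's theorem, in the form \cite[Theorem~4.4]{BM}, to the product of those $h_j$ which do not vanish identically. We get finitely many analytic maps $\pi\colon\Omega\to\R^q\times\R^r$, with $\Omega\subset\R^{q+r}$ open, and compact sets $L\subset\Omega$. The sets $\pi(L)$ cover $Z\times T$, and each $h_j\circ\pi$ is either zero or a monomial times a nowhere vanishing function.

Let $\pi_2$ be the second component of $\pi$. By Sard's theorem, almost every $t$ is a regular value of the restriction of each $\pi_2$ to each coordinate subspace. Fix such a $t$. Let $\omega\in L\cap\pi_2^{-1}(t)$, and let $I$ be the set of indices with $\omega_i\neq0$. At all points near $\omega$ we can write $e=d\pi_2(X)$, where $X$ is a combination of the vectors $\partial_i$, $i\in I$, with bounded coefficients. The coordinates indexed by $I$ stay away from zero, so $|X(h_j\circ\pi)|\lesssim|h_j\circ\pi|$. Put $(w,e)=d\pi(X)$. The constant is uniform because $L\cap\pi_2^{-1}(t)$ is compact.
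\end{proof}

\section{Lifting of vector fields}

In this section, we construct the vector fields whose flows will give $\alpha$-equivalences.

\begin{dfn}
An \emph{$\alpha$-pair} for a smooth map $F$ consists of vector fields $\xi$ on the source and $\eta$ on the target such that:
\begin{enumerate}
\item $dF(\xi)=\eta\circ F$, and $\xi$ is tangent to the boundary;
\item $\eta$ is locally Lipschitz, and $\xi$ is locally Lipschitz with respect to $d_F$.
\end{enumerate}
\end{dfn}

This notion is invariant under diffeomorphisms of the source and target. The $\alpha$-pairs form a module over the locally Lipschitz functions on the target. For fixed $\eta$, the fields $\xi$ can be glued by smooth partitions of unity on the source.

Let $X$ be a compact subset of the half-space $\{x_1\geq0\}\subset\R^m$. We regard $X\cap\{x_1=0\}$ as its boundary. Let $F$ be an analytic map of a neighborhood of $X$ into $\R^q$. For $a\in X$, put
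\begin{gather*}
\Lambda(a)=\operatorname{diag}(x_1(a),1,\dots,1),\qquad A(a)=dF_a\,\Lambda(a),\\
\sigma(a)=\min_{|w|=1}|A(a)^{\mathsf T}w|.
\end{gather*}
Then $\sigma$ vanishes exactly on $\Sigma(F)$, and every $q\times q$ minor of $A$ is $O(\sigma)$.

\begin{dfn}\label{dfn:degree}
Let $\nu\geq1$. We say that $F$ has \emph{critical degree at most $\nu$} if $X$ is a finite disjoint union of compact sets, on each of which the following holds. For $l=1,\dots,m$, there is a monic polynomial $P_l(b;z)$ of degree $\nu$ in $z$, whose coefficients are analytic in $b$ near the image of that set, such that
\[
|P_l(F(a);x_l(a))|\lesssim\sigma(a).
\]
\end{dfn}

\begin{prop}\label{prop:lift}
Suppose that $F$ has critical degree at most $\nu$, and put $\alpha=1/(2\nu)$. Let $Y\supset F(X)$ be compact, and let $\tau\colon\R^q\to\R^r$ be linear. Then, for almost every $t\in\R^r$ and every unit vector $e\in\R^r$, there is an $\alpha$-pair $(\xi,\eta)$ on $X$ and $Y$ such that $\tau(\eta(b))=e$ whenever $\tau(b)=t$.
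\end{prop}

The proof occupies the rest of this section. Let $\mathcal H$ consist of $x_1$ and of the functions
\[
D_{l,k}(a)=(\partial_z^kP_l)(F(a);x_l(a)),\qquad 1\leq l\leq m,\quad 0\leq k\leq\nu .
\]
These are analytic near $X$. Consider finitely many points $a_i\in X$ and $b_j\in Y$, with repetitions allowed, and vectors $\theta_i\in\R^m$ and $w_j\in\R^q$. We attach $w_j$ to the point $b_j$, and $dF(\theta_i)=dF_{a_i}(\theta_i)$ to the point $F(a_i)$. The vectors form a \emph{$C$-system} if:
\begin{itemize}
\item[(S1)] $|\theta_i|\leq C$, $|w_j|\leq C$, and $|\theta_i-\theta_{i'}|\leq C|a_i-a_{i'}|$;
\item[(S2)] vectors attached to points $b$ and $b'$ differ by at most $C|b-b'|$;
\item[(S3)] $|dh_{a_i}(\theta_i)|\leq C|h(a_i)|$ for all $h\in\mathcal H$;
\item[(S4)] $|\tau(w_j)-e|\leq C|\tau(b_j)-t|$.
\end{itemize}
The $C$-systems on a given configuration form a compact convex set, and they restrict to subconfigurations. By (S3) with $h=x_1$, each $\theta_i$ is tangent to the boundary.

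Put $\mu=2^m$ and $\kappa=2^q$. Apply Lemma~\ref{lem:log} to $Z=X^{\mu(q\kappa+1)}\times Y^\kappa$ and to the following functions: the coordinates of $a_i-a_{i'}$; the coordinates of the differences between any two of the points $F(a_i)$, $b_j$; the functions $h(a_i)$; and the coordinates of $\tau(b_j)-t$. We may assume $t\in\tau(Y)$, since otherwise the zero pair will do. For almost every such $t$, we obtain $C_0$ such that
\begin{equation}\label{eq:systems}
\text{every configuration in $Z$ carries a $C_0$-system.}
\end{equation}
From now on $t$, $e$ and $C_0$ are fixed.

\begin{lem}\label{lem:eta}
There is a Lipschitz map $\eta\colon Y\to\R^q$ such that every configuration $(a_1,\dots,a_\mu;b)$ carries a $C_0$-system in which the vector $w$ at $b$ equals $\eta(b)$.
\end{lem}

\begin{proof}
For $\mathbf a\in X^\mu$, let $K_{b,\mathbf a}$ be the set of vectors $w$ occurring in $C_0$-systems on $(\mathbf a;b)$. It is compact and convex, and so is $K_b=\bigcap_{\mathbf a}K_{b,\mathbf a}$.

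Given $b_1,\dots,b_\kappa\in Y$, let $\mathcal K_{j,\mathbf a}\subset\R^{q\kappa}$ be the set of $(w_1,\dots,w_\kappa)$ such that
\[
w_j\in K_{b_j,\mathbf a},\qquad |w_i|\leq C_0,\qquad |w_i-w_{i'}|\leq C_0|b_i-b_{i'}|\quad\text{for all }i,i'.
\]
Any $q\kappa+1$ of these compact convex sets involve at most $\mu(q\kappa+1)$ points of $X$. They therefore have a common point, by \eqref{eq:systems}. By Helly's theorem, all of them have a common point. Hence Theorem~\ref{thm:FS} applies to the sets $K_b$.
\end{proof}

By (S4), we have $\tau(\eta(b))=e$ whenever $\tau(b)=t$. It remains to lift $\eta$. The next lemma says that a system with small image can be replaced by a small system with the same image. It is the only place where the critical degree is used.

\begin{lem}\label{lem:small}
Let $\theta_i$, $i\in I$, be vectors at finitely many points $a_i\in X$, satisfying \textup{(S1)--(S3)} with $C=2C_0$. Suppose that $|dF(\theta_i)|\lesssim\delta$, where $0<\delta\lesssim1$. Then there are vectors $\zeta_i$, tangent to the boundary, such that
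\[
dF(\zeta_i)=dF(\theta_i),\qquad |\zeta_i|\lesssim\delta^\alpha,\qquad |\zeta_i-\zeta_{i'}|\lesssim d_F(a_i,a_{i'}).
\]
\end{lem}

\begin{proof}
Let $\vartheta$ be the $l$-th coordinate of $\theta_i$. At the point $a_i$ we have $dD_{l,k}(\theta_i)=D_{l,k+1}\vartheta+O(\delta)$. So (S3) gives
\[
|D_{l,k+1}|\,|\vartheta|\lesssim|D_{l,k}|+\delta,\qquad 0\leq k<\nu .
\]
As $\vartheta$ is bounded, induction yields $|D_{l,k}|\,|\vartheta|^k\lesssim|D_{l,0}|+\delta$. Since $D_{l,\nu}=\nu!$ and $|D_{l,0}|\lesssim\sigma$, we conclude that
\begin{equation}\label{eq:pointwise}
|\theta_i|\lesssim(\sigma(a_i)+\delta)^{1/\nu}.
\end{equation}

Let $I_0$ be the set of $i$ with $\sigma(a_i)\leq\delta^{1/2}$. Put
\[
\chi_i=\max\Bigl(0,\ 1-\delta^{-\alpha}\min_{j\in I_0}|a_i-a_j|\Bigr),
\]
with $\chi_i=0$ if $I_0$ is empty. By \eqref{eq:pointwise}, $|\theta_i|\lesssim\delta^\alpha$ on $I_0$. By (S1), the same bound holds wherever $\chi_i>0$. Since $|\chi_i-\chi_{i'}|\leq\delta^{-\alpha}|a_i-a_{i'}|$, it follows that
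\begin{equation}\label{eq:first}
|\chi_i\theta_i|\lesssim\delta^\alpha,\qquad |\chi_i\theta_i-\chi_{i'}\theta_{i'}|\lesssim|a_i-a_{i'}|.
\end{equation}

For $i\notin I_0$, put $H_i=\Lambda A^+$ at $a_i$, where $A^+=A^{\mathsf T}(AA^{\mathsf T})^{-1}$. This is a right inverse of $dF$ with values tangent to the boundary. It satisfies
\[
\|H_i\|\lesssim\delta^{-1/2},\qquad \|H_i-H_{i'}\|\lesssim\delta^{-1}|a_i-a_{i'}|.
\]
To see the second estimate, note that the derivative of $A\mapsto A^+$ is $O(\|A^+\|^2)$. If $\|A(a_i)-A(a_{i'})\|\leq\delta^{1/2}/2$, we integrate along the segment joining these matrices. Otherwise we use the first estimate.

Put $\gamma_i=H_i\,dF(\theta_i)$ for $i\notin I_0$, and $\gamma_i=0$ for $i\in I_0$. Then $|\gamma_i|\lesssim\delta^{1/2}\lesssim\delta^\alpha$. For $i,i'\notin I_0$, (S2) gives
\begin{align*}
|\gamma_i-\gamma_{i'}|&\lesssim|a_i-a_{i'}|+\delta^{-1/2}\min(\delta,|F(a_i)-F(a_{i'})|)\\
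&\leq|a_i-a_{i'}|+|F(a_i)-F(a_{i'})|^{1/2}\lesssim d_F(a_i,a_{i'}).
\end{align*}
If $i'\in I_0$, then $|(1-\chi_i)\gamma_i|\lesssim|a_i-a_{i'}|$. Hence $(1-\chi_i)\gamma_i$ is Lipschitz for $d_F$ on all of $I$. By \eqref{eq:first}, the vectors $\zeta_i=\chi_i\theta_i+(1-\chi_i)\gamma_i$ have the required properties.
\end{proof}

\begin{lem}\label{lem:finite}
For any $a_1,\dots,a_\mu\in X$, there are vectors $\xi_i$, tangent to the boundary, such that
\[
dF(\xi_i)=\eta(F(a_i)),\qquad |\xi_i|\lesssim1,\qquad |\xi_i-\xi_{i'}|\lesssim d_F(a_i,a_{i'}).
\]
\end{lem}

\begin{proof}
Put $b_i=F(a_i)$. For each $j$, Lemma~\ref{lem:eta} gives a $C_0$-system $(\theta^j_i)_i$ on $(a_1,\dots,a_\mu;b_j)$ whose vector at $b_j$ is $\eta(b_j)$. By (S2),
\begin{equation}\label{eq:approx}
|dF(\theta^j_i)-\eta(b_j)|\leq C_0|b_i-b_j|.
\end{equation}
For $I\subset\{1,\dots,\mu\}$, let $\delta(I)$ be the diameter of $\{b_i\mid i\in I\}$. We prove the following by induction on $|I|$: for each $j\in I$, there are vectors $\xi_i$, $i\in I$, as in the statement, with the additional property
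\[
|\xi_i-\theta^j_i|\lesssim\delta(I)^\alpha .
\]
The induction has at most $\mu$ steps, so the constants remain uniform.

If $\delta(I)=0$, take $\xi_i=\theta^j_i$. Suppose that $\delta=\delta(I)>0$. Join two indices when the corresponding points $b_i$ are closer than $\delta/\mu$. The resulting graph is disconnected. So $I=I_1\sqcup I_2$, where both parts are non-empty and $|b_i-b_{i'}|\geq\delta/\mu$ for $i\in I_1$, $i'\in I_2$.

For $c=1,2$, choose $j_c\in I_c$, and let $\xi^c_i$ be the vectors given by the induction hypothesis for $I_c$ and $j_c$. The vectors $\theta_i^{j_c}-\theta_i^j$, $i\in I_c$, have images $O(\delta)$, by \eqref{eq:approx} and the Lipschitz property of $\eta$. Lemma~\ref{lem:small} replaces them by vectors $\zeta^c_i$. Put
\[
\xi_i=\xi^c_i-(\theta_i^{j_c}-\theta_i^j)+\zeta^c_i,\qquad i\in I_c .
\]
Then $dF(\xi_i)=\eta(b_i)$, and $\xi_i-\theta^j_i=(\xi^c_i-\theta_i^{j_c})+\zeta_i^c=O(\delta^\alpha)$. Within each $I_c$, all three summands are Lipschitz for $d_F$. For $i\in I_1$ and $i'\in I_2$, we have
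\[
|\xi_i-\xi_{i'}|\lesssim|\theta^j_i-\theta^j_{i'}|+\delta^\alpha\lesssim|a_i-a_{i'}|+|b_i-b_{i'}|^\alpha .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
For $a\in X$, let $K_a$ be the set of vectors $\xi$ which are tangent to the boundary and satisfy $dF_a(\xi)=\eta(F(a))$ and $|\xi|\leq C$. If $C$ is large, Lemma~\ref{lem:finite} shows that Theorem~\ref{thm:FS} applies to these sets on the metric space $(X,d_F)$.
\end{proof}

\section{Density of H\"older stable maps}

We now come to the main result.

\begin{thm}\label{thm:main}
For all $n,p\geq1$, there is $\alpha=\alpha(n,p)>0$ with the following property. For every compact $n$-manifold $M$, possibly with boundary, and every $p$-manifold $N$ without boundary, the $\alpha$-stable maps form an open dense subset of $C^\infty(M,N)$.
\end{thm}

We first fix the exponent. Let $\E_x$ be the ring of smooth function germs at $x\in M$, taken in a closed $n$-manifold containing $M$, and let $\m_x$ be its maximal ideal. For a map $f$, let $I_x\subset\E_x$ be the ideal generated by $f^*\m_{f(x)}$. Let $J_x$ be the ideal of $p\times p$ minors of $df$, which is zero if $n<p$.

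We use Tougeron's theorem that finite singularity type is generic \cite{Tougeron}, \cite[Chapters~III and IV]{GWDL}: \emph{there is $k$, depending only on $n$ and $p$, such that the maps of a closed $n$-manifold with $\dim\E_x/(I_x+J_x)\leq k$ at every point form an open dense set.} Choose $k\geq1$ valid for both $(n,p)$ and $(n-1,p)$. We obtain an open dense set $\mathcal G\subset C^\infty(M,N)$ of maps $f$ such that $f$ and $f|_{\partial M}$ both satisfy this bound.

Let $A_x$ be the matrix of $df$ at an interior point. At a boundary point, multiply its first column by $x_1$, as in \S3. Let $J^\partial_x$ be the ideal of $p\times p$ minors of $A_x$. For $f\in\mathcal G$, we have
\begin{equation}\label{eq:ideal}
\m_x^{2k}\subset I_x+J^\partial_x\qquad\text{for all }x\in M.
\end{equation}
This is clear in the interior. On the boundary, let $J'_x$ be generated by the minors which omit the first column. Then $\m_x^k$ lies both in $I_x+J_x$ and in $I_x+J'_x+(x_1)$. Their product lies in $I_x+J'_x+x_1J_x\subset I_x+J_x^\partial$.

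Let $\nu$ be the number of monomials of degree less than $2k$ in $n$ variables, and put
\[
\alpha=1/(2\nu).
\]

\begin{lem}\label{lem:family}
Every non-empty open subset of $C^\infty(M,N)$ contains a member $f=f_{t_0}$ of a smooth family $f_t$, $t\in T\subset\R^r$, with the following properties. Let $y\in N$, and put $S=\Sigma(f)\cap f^{-1}(y)$.
\begin{enumerate}
\item The set $S$ is finite, and the derivatives $\partial f_t/\partial t_i$ at $t_0$ span the real vector space $\bigoplus_{x\in S}\E_x^p/(A_x\E_x^n+I_x\E_x^p)$.
\item If $S\neq\emptyset$, the germ of $F(x,t)=(f_t(x),t)$ at $S\times\{t_0\}$ has $\alpha$-pairs $(\xi^i,\eta^i)$, $1\leq i\leq r$, such that the $t$-component of $\eta^i(y,t_0)$ is the $i$-th basis vector.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{Whitney}, we may assume that $M$ is a domain with analytic boundary in a compact analytic submanifold of $\R^K$. We may also assume that $N$ is an analytic submanifold of $\R^L$, with an analytic tubular retraction $\varpi$. Polynomial maps are dense in $C^\infty(M,\R^L)$. So there is an open ball $T$ in the space of polynomial maps $\R^K\to\R^L$ of some large degree, such that every $f_t=\varpi\circ t|_M$ lies in $\mathcal G$ and in the given open set. We take the degree so large that arbitrary $2k$-jets can be prescribed at any $p+1$ points. We show that almost every $t_0\in T$ has the required properties.

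(1) The $1$-jets of $f_t$ at $p+1$ distinct points depend submersively on $t$. The condition $x\in\Sigma(f_t)$ leaves at most $p-1$ dimensions for $x$, in the interior as well as on the boundary. The equality of $p+1$ values has codimension $p^2$, which exceeds $(p+1)(p-1)$. By Sard's theorem, for almost every $t_0$ we have $|S|\leq p$ for all $y$. Each summand in (1) is annihilated by $I_x$, and by $J^\partial_x$ because of Cramer's rule. So it is annihilated by $\m_x^{2k}$, by \eqref{eq:ideal}. The choice of the degree now gives (1).

(2) Fix any $(y_1,t_1)\in N\times T$. By \eqref{eq:ideal}, the set $\Sigma(f_{t_1})\cap f_{t_1}^{-1}(y_1)$ is finite. Let $x$ be one of its points. Consider the ring of analytic germs at $(x,t_1)$ modulo the ideal of maximal minors of the matrix $A$ associated with $F$. These minors generate the same ideal as those associated with $f_t$. By \eqref{eq:ideal} and the Weierstrass preparation theorem, this ring is generated by $\nu$ elements over the ring of analytic germs at $(y_1,t_1)$. By the Cayley--Hamilton theorem, each source coordinate satisfies a monic equation of degree $\nu$ modulo the minors. Thus $F$ has critical degree at most $\nu$ on a small compact neighborhood of $(x,t_1)$.

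Let $X$ be the disjoint union of these neighborhoods, placed in one half-space by means of charts. Since $M$ is compact, $(y_1,t_1)$ has a neighborhood $W$ such that $\Sigma(F)\cap F^{-1}(W)$ lies in the interior of $X$ relative to $M\times T$. Apply Proposition~\ref{prop:lift}, with $\tau$ the projection to the $t$-coordinates. It gives (2) for all $(y,t_0)\in W$ with $t_0$ outside a null set. Countably many such sets $W$ cover $N\times T$.
\end{proof}

\begin{lem}\label{lem:deformation}
Let $f$ be as in Lemma~\ref{lem:family}, and let $g_s$ be any smooth one-parameter family of maps with $g_0=f$. Then $g_s$ is $\alpha$-equivalent to $f$ for all sufficiently small $|s|$.
\end{lem}

\begin{proof}
Put $G(x,s)=(g_s(x),s)$. We construct an $\alpha$-pair for $G$ whose $s$-components are equal to $1$, and integrate it.

\emph{Step 1: near the critical points of one fiber.} Let $y\in N$ have $S\neq\emptyset$. In a chart at $y$, consider the germ at $S\times\{(t_0,0)\}$ of
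\[
\widehat G(x,t,s)=(\hat g(x,t,s),t,s),\qquad \hat g=f_t+g_s-f .
\]
Take the module of germs of $\R^p$-valued functions modulo the derivatives of $\hat g$ along vector fields in the $x$-directions which are tangent to the boundary. By Lemma~\ref{lem:family}(1) and the Malgrange preparation theorem \cite[Chapter~IV]{GG}, the classes $\partial\hat g/\partial t_i$ generate it over the smooth germs on the target. Expressing $\partial\hat g/\partial s$ in terms of them, we get a smooth pair $(\xi^0,\eta^0)$ for $\widehat G$ with $s$-components $1$.

The flows of this pair identify $\widehat G$ with $F\times\id$. They preserve $s$ and the boundary, and the identification is the identity on $\{s=0\}$. So the pairs of Lemma~\ref{lem:family}(2) give $\alpha$-pairs $(\hat\xi^i,\hat\eta^i)$ for $\widehat G$, with zero $s$-components. The matrix of $t$-components of the fields $\hat\eta^i$ is the identity at the base point. Nearby, it therefore has a Lipschitz inverse.

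Hence there are Lipschitz functions $\lambda_i$ on the target such that $\eta^0-\sum\lambda_i\hat\eta^i$ has zero $t$-component. Its lift $\xi^0-\sum(\lambda_i\circ\widehat G)\hat\xi^i$ then has zero $t$-component too. Restricting to $t=t_0$, we obtain an $\alpha$-pair $(\xi_y,\eta_y)$ for the germ of $G$ at $S\times\{0\}$, with $s$-components $1$.

\emph{Step 2: gluing.} If $S=\emptyset$, put $\eta_y=\partial_s$. In either case, $(y,0)$ has a neighborhood $W_y$ such that $\Sigma(G)\cap G^{-1}(W_y)$ lies in the domain of $\xi_y$, which is empty in the case $S=\emptyset$. Off $\Sigma(G)$, the differential $dG$ has a smooth right inverse with values tangent to the boundary. This gives a locally Lipschitz lift of $\eta_y$ there. A partition of unity on the source now yields an $\alpha$-pair over all of $W_y$.

Next, cover the compact set $f(M)$ by finitely many of these neighborhoods, and use a partition of unity on $N$. We obtain an $\alpha$-pair $(\xi,\eta)$ for $G$, defined for small $|s|$, whose $s$-components are $1$. We can arrange that $\eta=\partial_s$ outside a compact subset of $N$. After shrinking the range of $s$, compactness makes both Lipschitz conditions global.

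\emph{Step 3: integration.} The flow $\psi_s$ of $\eta$ is bi-Lipschitz. Since $\xi$ is continuous, it has local integral curves through every point, in $\partial M$ as well as in the interior. The map $G$ sends them to integral curves of $\eta$. For two integral curves $(x(s),s)$ and $(x'(s),s)$, we therefore have
\[
|\dot x(s)-\dot x'(s)|\lesssim|x(s)-x'(s)|+|f(x(0))-f(x'(0))|^\alpha .
\]
By Gronwall's inequality, $d_{g_s}(x(s),x'(s))\lesssim d_f(x(0),x'(0))$. The same estimate holds between any two times. In particular, integral curves are unique, and those starting in the interior never reach the boundary. So $\xi$ has a flow $\varphi_s\colon(M,d_f)\to(M,d_{g_s})$, which is bi-Lipschitz and satisfies $g_s\circ\varphi_s=\psi_s\circ f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to show that every $f$ as in Lemma~\ref{lem:family} is $\alpha$-stable. Otherwise, there is a sequence $h_j\to f$ of maps which are not $\alpha$-equivalent to $f$. Passing to a subsequence, we may assume that $\|h_j-f\|_{C^j}\leq2^{-j^2}$. We put this sequence on a smooth curve, as in the special curve lemma of \cite{KM}. Take a smooth function $\beta$, supported in $(3/4,3/2)$, with $\beta(1)=1$. For small $|s|$, put
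\[
g_s=\varpi\circ\Bigl(f+\sum_j\beta(2^js)(h_j-f)\Bigr).
\]
The summands have disjoint supports in $s$. Their derivatives of any fixed order tend to zero faster than any power of $2^{-j}$. So $g_s$ is a smooth family with $g_0=f$, and $g_{2^{-j}}=h_j$ for large $j$. This contradicts Lemma~\ref{lem:deformation}.
\end{proof}

\begin{rem}
Theorem~\ref{thm:main} contains the density of $C^0$ stable maps for compact manifolds, with or without boundary. It also shows that a generic map cannot be perturbed so as to change the ambient bi-Lipschitz type of its image, or the collection of bi-Lipschitz types of its level sets. We have not treated proper maps of non-compact manifolds.
\end{rem}

\section{Decay of the exponent}

In this section, we show that no exponent works in all dimensions. This happens already for maps whose regular level sets are curves, as in \cite{Saeki,SY}.

\begin{thm}\label{thm:decay}
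Let $m\geq4$, $p\geq m(m+1)/2-2$, $n=p+1$ and $2/(2m-3)<\alpha\leq1$. Then some non-empty open subset of $C^\infty(M,N)$ contains no $\alpha$-stable map. Consequently, any choice of exponents in Theorem~\ref{thm:main} satisfies $\alpha(p+1,p)=O(p^{-1/2})$.
\end{thm}

We begin with a rigidity lemma. Its proof uses rescaling limits, as in \cite{Sampaio,Nguyen}. Consider germs at the origin
\[
F(v,x)=(v,g(v,x)),\qquad F'(v,x)=(v,g'(v,x)),\qquad v\in\R^{p-1},\ x\in\R^2 .
\]
We normalize them by $g(v,0)=g'(v,0)=0$. Let $h$ and $h'$ be the terms of degree $m$ in the Taylor series of $g(0,x)$ and $g'(0,x)$. Let $B,B'\colon\R^{p-1}\to(\R^2)^*$ be the mixed second derivatives of $g$ and $g'$ at the origin.

\begin{lem}\label{lem:rigid}
Suppose that $g(0,x)$ vanishes to order $m$, that $h$ has $m$ distinct real zero lines, that $B$ is surjective, and that $h'\neq0$. Suppose that $F$ and $F'$ are $\alpha$-equivalent, where $\alpha(m-3/2)>1$. Then $g'(0,x)$ vanishes to order $m$, and $h'\circ\Phi=ch$ for a linear isomorphism $\Phi$ and a constant $c\neq0$.
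\end{lem}

\begin{proof}
Let $(\varphi,\psi)$ be the equivalence. All estimates below are for $\epsilon\to0$, uniformly for $x$ in bounded sets.

Write $\varphi(0,\epsilon x)=(v',\epsilon\Phi_\epsilon(x))$. We have $F(0,\epsilon x)=O(\epsilon^m)$ and $\psi$ is Lipschitz, so $v'=O(\epsilon^m)$. Since $\epsilon^{\alpha m}=o(\epsilon)$, we get
\[
C^{-1}|x-y|-o(1)\leq|\Phi_\epsilon(x)-\Phi_\epsilon(y)|\leq C|x-y|+o(1).
\]
Along a sequence $\epsilon\to0$, the maps $\Phi_\epsilon$ therefore converge to a bi-Lipschitz embedding $\Phi\colon\R^2\to\R^2$ with $\Phi(0)=0$. Its image is open, by invariance of domain. Comparing last components gives
\[
|g'(0,\epsilon\Phi_\epsilon(x))|\lesssim\epsilon^m(|h(x)|+o(1)).
\]
Hence $g'(0,x)$ has no terms of degree less than $m$, and $|h'\circ\Phi|\lesssim|h|$. It remains to show that $\Phi$ is linear, for then $h'\circ\Phi$ is a non-zero form of degree $m$ vanishing on the $m$ zero lines of $h$.

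Put $\rho=\epsilon^{m-3/2}$, so that $\rho^\alpha=o(\epsilon)$. For $v=O(\rho)$, we have
\begin{equation}\label{eq:linear}
g(v,\epsilon x)=\epsilon\,(Bv)(x)+o(\epsilon\rho),\qquad g'(v,\epsilon x)=\epsilon\,(B'v)(x)+o(\epsilon\rho).
\end{equation}
Let $\ell$ be a non-zero linear form, choose $u$ with $Bu=\ell$, and put $a(x)=(\rho u,\epsilon x)$. Its $d_F$-distance from $(0,\epsilon x)$ is $o(\epsilon)$. Hence
\[
\varphi(a(x))=(v'(x),\ \epsilon\Phi(x)+o(\epsilon)).
\]
As $\psi$ is Lipschitz, $v'(x)=O(\rho)$ and $v'(x)-v'(0)=O(\epsilon\rho)$. Along a subsequence, $B'v'(0)/\rho$ converges to a linear form $\ell'$. By \eqref{eq:linear}, the last components of $F(a(x))$ and $F'(\varphi(a(x)))$, divided by $\epsilon\rho$, tend to $\ell(x)$ and $\ell'(\Phi(x))$. Therefore
\begin{equation}\label{eq:web}
|\ell'(\Phi(x))-\ell'(\Phi(y))|\lesssim|\ell(x)-\ell(y)|.
\end{equation}

We claim that $\ell'\neq0$. Suppose otherwise, and put $a'=(v'(0),\epsilon\Phi(y))$. Then $F'(a')-F'(\varphi(a(0)))=o(\epsilon\rho)$, and so $F(\varphi^{-1}(a'))=(\rho u,0)+o(\epsilon\rho)$. On the other hand, the $d_{F'}$-distance from $a'$ to $\varphi(0,\epsilon y)$ is $o(\epsilon)$. So the $x$-component of $\varphi^{-1}(a')$ is $\epsilon y+o(\epsilon)$. Now \eqref{eq:linear} gives $\ell(y)=0$ for every $y$, which is absurd.

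Apply this to $\ell_1=x_1$, $\ell_2=x_2$ and $\ell_3=x_1+x_2$. By \eqref{eq:web}, we have $\ell_i'\circ\Phi=H_i\circ\ell_i$, with $H_i$ continuous and $H_i(0)=0$. No $H_i$ vanishes identically, because $\Phi$ has open image. It follows that $\ell'_1$ and $\ell'_2$ are independent. Writing $\ell_3'=c_1\ell'_1+c_2\ell_2'$, we get
\[
H_3(x_1+x_2)=c_1H_1(x_1)+c_2H_2(x_2).
\]
Thus $H_3=c_1H_1=c_2H_2$ is additive, hence linear, and $c_1c_2\neq0$. So $\Phi$ is linear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
As in \cite{MatherVI}, we vary a critical value of a modulus. For a form $h$ with $m$ distinct real zero lines, let $\omega(h)$ be the sum of the $j$-invariants of all quadruples of these lines. Put
\[
h_\lambda=(x_1-\lambda x_2)\prod_{i=1}^{m-1}(x_1-ix_2).
\]
The $j$-invariants of real quadruples are positive, so the rational function $\omega(h_\lambda)$ tends to infinity as $\lambda\to1$. Changing the sign of $\omega$ if necessary, choose $\lambda_0>m$ at which this function has positive derivative.

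The polynomials in $x$ with terms of degrees $1,\dots,m-1$ form a space of dimension $n_0=m(m+1)/2-1$, and $n_0\leq n$. Let $q_1,\dots,q_{n_0-2}$ span a complement in it to the two partial derivatives of $h_{\lambda_0}$. For $w\in\R^{n-n_0}$, define
\[
F(w,u,x)=\Bigl(w,\ u,\ h_{\lambda_0-|w|^2}(x)+\sum_iu_iq_i(x)\Bigr)
\]
on a product $D$ of small closed balls. We regard $D$ as a subset of the interior of $M$, and the target as a chart of $N$.

Let $G\colon M\to N$ be close to $F$ on $D$. Using its first $p-1$ components as coordinates $v$, write it there as $(v,g(v,x))$. Let $S(G)\subset D$ be the set where the $x$-derivatives of $g$ of orders $1,\dots,m-1$ vanish. For $F$, these $n_0$ equations have invertible Jacobian with respect to $(u,x)$ at the origin. By the implicit function theorem, $S(G)$ is a graph over the $w$-ball.

Applying $\omega$ to the term of degree $m$ gives a function $\omega_G$ on $S(G)$. For $G=F$, it is $\omega(h_{\lambda_0-|w|^2})$. So the maximum of $\omega_G$ is attained in the interior of $D$.

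Let $G_s$ be obtained by adding $s\,\partial h_\lambda/\partial\lambda$ to the last component of $G$ near $D$, with a cut-off outside $D$. Then $\partial\omega_{G_s}/\partial s>0$ for small $|s|$, since this holds for $F$. Hence $\max\omega_{G_s}$ is strictly increasing in $s$. These statements hold on a non-empty open set of maps $G$. After shrinking $D$ and this set, Lemma~\ref{lem:rigid} applies to the germ of any $G_{s'}$ at a point of $S(G_{s'})$ and the germ of any $G_s$ at an arbitrary point of $D$.

Suppose that such a $G$ is $\alpha$-stable. For small $|s|$, choose an $\alpha$-equivalence $(\varphi_s,\psi_s)$ from $G_s$ to $G$, and a point $b_s$ where $\omega_{G_s}$ is maximal. Choose $O_s$ in a fixed countable base of $M$ with $\varphi_s(b_s)\in O_s\subset\varphi_s(D)$. There are $s<s'$ with $O_s=O_{s'}$. Then the point $c=\varphi_s^{-1}\varphi_{s'}(b_{s'})$ lies in $D$, and the germ of $G_s$ at $c$ is $\alpha$-equivalent to the germ of $G_{s'}$ at $b_{s'}$. By Lemma~\ref{lem:rigid}, we have $c\in S(G_s)$ and
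\[
\omega_{G_s}(c)=\max\omega_{G_{s'}}>\max\omega_{G_s}.
\]
This is a contradiction.
\end{proof}

\begin{rem}
The exponent obtained in \S4 is not claimed to be optimal. Theorems~\ref{thm:main} and \ref{thm:decay} leave the exact value of the best exponent undetermined.
\end{rem}

\end{document}
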